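\documentclass[aps,pre,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\rr}{\mathbf r}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Vortex Lines Expulsion and Phase Coherence in Inhomogeneous Lattices\\ up to the Critical Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the three-dimensional $XY$ model with inhomogeneous couplings and open boundaries is phase coherent on every connected region where the couplings exceed the bulk critical value. In a cube, long-range order holds uniformly up to the faces and corners at all temperatures below the bulk critical one. For slowly varying couplings we determine the limiting correlation function and show that macroscopic vortex lines are expelled from the whole supercritical region. This gives the exact coherence radius of a large trap, and removes the low-temperature restriction of earlier proofs of order in such geometries.
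\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Phase coherence and vortex lines are two sides of superfluidity in three dimensions: order survives while vortex loops stay small, and is lost when they proliferate \cite{kohring,shenoy}. Many superfluids of interest, from trapped atoms to the neutron liquid in the crust of a neutron star, are far from uniform. One then wants to know which part of the sample is coherent and where the vortex lines go. For rotating condensates this has been studied at the mean-field level \cite{sheehy}.

For thermal vortices the question was addressed by Iazzi, Bassan, Trombettoni, Schmidt and Fantoni \cite{iazzi}, who simulated an $XY$ model with position-dependent couplings on $21^3$ sites. They observed that vortex lines leave the strongly coupled region, that their density follows the local density approximation (LDA), and that the correlation with the centre disappears where $\beta J\sim0.5$.

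An LDA for free energies can be justified in considerable generality \cite{jex}, but it does not decide whether distant parts of a sample share one phase. In a system of size $R$, a phase twist changes the free energy by an amount of order $R$, and a vortex line by one of order $R\ln R$. Both are much smaller than the error of order $R^2$ caused by a change of boundary conditions.

The rigorous methods for long-range order do not settle the matter either. Infrared bounds \cite{fss} hold at all temperatures, but require reflection symmetric, periodic systems. The methods of Fr\"ohlich and Spencer \cite{fs} and of Garban and Spencer \cite{gs} avoid reflections, and there are recent results for random geometries \cite{dg,dm}; all of these need sufficiently low temperature. Order in finite geometries up to the bulk critical point is known for percolation \cite{gm}, for the Ising model \cite{bodineau} and, very recently, for general real-valued spins \cite{gkpps}. The proofs for spins rest on a positive surface tension, which vanishes in the $XY$ model \cite{fp}.

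In the present paper we reach the critical point for the Hamiltonian
\begin{equation}
H=-\sum_{\av{xy}}J_{xy}\cos(\phi_x-\phi_y),\qquad K_{xy}\equiv\beta J_{xy}\ge0,
\label{ham}
\end{equation}
on finite subsets of $\mathbb Z^3$ with open boundary conditions. Put $S_x=e^{i\phi_x}$ and $G(x,y)=\av{\cos(\phi_x-\phi_y)}$. Let $m(K)$ be the spontaneous magnetization of the infinite homogeneous lattice and $K_c=\inf\{K:m(K)>0\}$. Numerically $K_c\simeq0.454$ \cite{deng}; the proofs do not use this value.

\begin{theorem}
\label{T1}
For every $K>K_c$ there is $c(K)>0$ such that $G(x,y)\ge c(K)$ for all sites $x,y$ of any cube whose couplings are all at least $K$.
\end{theorem}

In particular, a half-space and an octant order at the bulk critical temperature. For slowly varying couplings we obtain the exact limit. Let $\Omega\subset\mathbb R^3$ be bounded and open, with boundary of zero volume, and let $\kappa\ge0$ be continuous on $\mathbb R^3$. Consider the sites of $R\Omega$ with
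\begin{equation}
K_{xy}=\kappa\Big(\frac{x+y}{2R}\Big),\qquad \Omega_+=\{\rr\in\Omega:\kappa(\rr)>K_c\}.
\label{trap}
\end{equation}

\begin{theorem}
\label{T2}
Let $x/R\to\rr$ and $y/R\to\rr'$ as $R\to\infty$, where $\rr\ne\rr'$ lie in the same component of $\Omega_+$. Then, with $m(K^-)$ denoting the left limit,
\begin{equation}
m(\kappa(\rr)^-)\,m(\kappa(\rr')^-)\le\liminf G(x,y)\le\limsup G(x,y)\le m(\kappa(\rr))\,m(\kappa(\rr')).
\label{main}
\end{equation}
The upper bound holds for any distinct $\rr,\rr'\in\Omega$.
\end{theorem}

Since $m$ is monotone, the two sides of (\ref{main}) agree outside a countable set of values of $\kappa$. To describe macroscopic vortex lines, take a Lipschitz function $\chi\ge0$ of compact, arbitrarily small support with $\chi(0)>0$, and define
\[
\psi_R(\rr)=R^{-3}\sum_x\chi(\rr-x/R)S_x,\qquad
\psi(\rr)=\int_\Omega\chi(\rr-\rr')\,m(\kappa(\rr'))\,d\rr' .
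\]

\begin{theorem}
\label{T3}
Suppose that $\Omega_+$ is nonempty and connected, and that the level sets $\{\kappa=t\}$, $t\ge K_c$, have zero volume. Then $\psi_R$ converges in law, in the uniform norm, to $e^{i\Theta}\psi$, with a single uniformly distributed phase $\Theta$. With probability tending to one, $\psi_R$ has no zero in $\overline{\Omega}_+$ and no winding along any closed curve in it.
\end{theorem}

The paper is organized as follows. In Section \ref{homog} we derive the necessary correlation inequalities and treat homogeneous boxes with open boundaries, proving Theorem \ref{T1}. In Section \ref{inhomog} we pass to inhomogeneous couplings, prove Theorems \ref{T2} and \ref{T3}, and apply them to the profiles of Ref.~\cite{iazzi}. Section \ref{concl} contains conclusions and open questions.

\section{The homogeneous limit}
\label{homog}

By a \emph{model} we mean (\ref{ham}) on a finite set of sites. For an integer vector $a$ let $Z(a)=\av{e^{ia\cdot\phi}}$, so that $G(x,y)=Z(\delta_x-\delta_y)$. We write $\|F\|=\av{|F|^2}^{1/2}$, and $|z|$ for the maximum norm of a lattice vector.

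An \emph{average} is a convex combination of the $S_x$, and $S_Q$ is the uniform average over a set $Q$. Coherence of two averages is measured by the pseudometric $d(X,Y)=\|\tilde X-\tilde Y\|$, where $\tilde X=X/\|X\|$. It satisfies
\begin{equation}
\av{X\bar Y}=\|X\|\,\|Y\|\big(1-\tfrac12d(X,Y)^2\big),\qquad
d(X,Y)\le\frac{2\|X-\lambda Y\|}{\|X\|}\quad(\lambda\ge0).
\label{dist}
\end{equation}

We recall five classical results.
\begin{enumerate}
\item[(A)] $Z(a)$ is nonnegative and nondecreasing in each coupling, also when boundary phases are fixed to zero \cite{ginibre}.
\item[(B)] In a finite region with couplings at most $K$ and arbitrary fixed boundary phases, $|\av{e^{ia\cdot\phi}}|$ is at most its value for couplings $K$ and zero boundary phases \cite{mmp}.
\item[(C)] For $K$ outside a countable set, the infinite-volume state with open boundaries is the rotation average of the one with zero boundary phases \cite{fp}. We call such $K$ \emph{regular}. In that state every average has $\|X\|\ge m(K)$.
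\item[(D)] For an average $Y$, the entire function $t\mapsto\av{e^{it\re Y}}$ has only real zeros \cite{leeyang}.
\item[(E)] $G(x,y)\le\exp\big[t_y-t_x+\sum_{\av{uv}}K_{uv}(\cosh(t_u-t_v)-1)\big]$ for every real function $t$ on the sites \cite{ms}.
\end{enumerate}
Let $\hat S_x$ be the conditional expectation of $S_x$ given the phases outside $x+[-s,s]^3$. If the couplings near $x$ are at most $K$, then (B) gives
\begin{equation}
|\hat S_x|\le m_s(K),
\label{cond}
\end{equation}
where $m_s(K)$ is the central magnetization of that cube with zero boundary phases. It is continuous in $K$ and decreases to $m(K)$ as $s\to\infty$. In the expectation of a product of spins at mutual distances larger than $2s+2$, each $S_x$ may be replaced by $\hat S_x$.

\medskip
\emph{Correlation inequalities.} The next four lemmas hold for arbitrary couplings. The first is a form of Ginibre's duplication argument \cite{ginibre}.

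\begin{lemma}
\label{L1}
Let $Z,Z'$ belong to models on the same sites with $K_{xy}\ge K'_{xy}$. For each $a$, the kernel $(p,q)\mapsto Z(a+p+q)Z'(p-q)$ on integer vectors is positive semidefinite. In particular
\begin{equation}
Z(a+b)^2Z(b)^2\le Z(a)Z(a+2b),\qquad G(x,z)\ge G(x,y)^2G(y,z)^2 .
\label{minor}
\end{equation}
\end{lemma}

\begin{proof}
The substitution $\phi=\alpha-\gamma$, $\phi'=\alpha+\gamma$ preserves Haar measure. The product of the Boltzmann factors becomes
\[
\exp\sum_{\rm bonds}\big[(K+K')\cos\nabla\alpha\cos\nabla\gamma+(K-K')\sin\nabla\alpha\sin\nabla\gamma\big],
\]
a positive semidefinite kernel in $(\alpha,\gamma)$. Integrating it against $e^{i(a+2p)\cdot\alpha}e^{-i(a+2q)\cdot\gamma}$ gives a positive multiple of the stated kernel. The first inequality is the minor on $\{0,b\}$ for $K'=K$. For the second take $a+b=\delta_x-\delta_y$ and $b=\delta_y-\delta_z$.
\end{proof}

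The second lemma says that many disjoint links in parallel lock a phase difference, even if each link is only moderately good. Its proof uses dual variables; the change of sign in it is known for single bonds from the covariance duality of Ref.~\cite{el}.

\begin{lemma}
\label{L2}
Let $B_1,\dots,B_k$ be disjoint sets of bonds of a model. Suppose that $G(x_j,y_j)\ge g>0$ when only the couplings in $B_j$ are kept. Then, in the full model,
\[
\Big\|\frac1k\sum_{j=1}^k\sin(\phi_{x_j}-\phi_{y_j})\Big\|^2\le\frac{2}{kg^2}.
\]
\end{lemma}

\begin{proof}
Let $B_0$ contain the remaining bonds, and let $Z_j$ refer to $B_j$ alone. The Boltzmann factor of $B_j$ is proportional to $\sum_aZ_j(a)e^{-ia\cdot\phi}$. Let $\mathbb E$ be the expectation over $(a_0,\dots,a_k)$ with $\sum_ja_j=0$ and weights proportional to $\prod_jZ_j(a_j)$. With $b_j=\delta_{x_j}-\delta_{y_j}$ put
\[
r_j^\pm=Z_j(a_j\pm b_j)/Z_j(a_j),\qquad q_j=(r_j^+-r_j^-)/2 .
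\]
By (\ref{minor}), $Z_j(a)=0$ implies $Z_j(a\pm b_j)=0$, so no terms are lost in forming these ratios. Integration over the phases gives $\av{\sin(b_j\cdot\phi)\sin(b_l\cdot\phi)}=-\mathbb E\,q_jq_l$ for $j\ne l$. Hence
\[
\Big\|\sum_j\sin(b_j\cdot\phi)\Big\|^2\le k+\sum_j\mathbb E\,q_j^2-\mathbb E\Big(\sum_jq_j\Big)^2 .
\]
By (\ref{minor}) again, $(r_j^\pm)^2\le g^{-2}Z_j(a_j\pm2b_j)/Z_j(a_j)$, whose expectation is at most $g^{-2}Z(2b_j)\le g^{-2}$. Thus $\mathbb E\,q_j^2\le g^{-2}$.
\end{proof}

A small sine still allows a phase jump of $\pi$. The next two lemmas exclude it. The first uses stable polynomials \cite{cosw,bh} and is a limit of Alexandrov's inequality for permanents; a related dimer limit of the $XY$ model is announced in Ref.~\cite{hlru}.

\begin{lemma}
\label{L3}
For averages $U,V$, the matrix $\Gamma_{xy}=\av{\bar S_x\bar S_yUV}\ge0$ has at most one positive eigenvalue. Moreover, for any sites $p,q,u,v$,
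\begin{equation}
\mathrm{Cov}\big(\cos(\phi_p-\phi_q),\cos(\phi_u-\phi_v)\big)\le3\max\{G(p,u),G(p,v)\}^{1/2}.
\label{cov}
\end{equation}
\end{lemma}

\begin{proof}
The Boltzmann factor is the uniform limit of $E_N=\prod(1+K_{xy}S_x/2NS_y)^N$, the product running over ordered pairs of neighbours. Regard the $S_x$ as complex variables. For large $n$, $P=E_NUV\prod_xS_x^n$ is a product of linear forms with nonnegative coefficients. It is therefore stable, meaning nonzero when all $\im S_x>0$.

Derivatives of stable polynomials are stable or zero, and a stable quadratic form with nonnegative coefficients has at most one positive eigenvalue \cite{cosw,bh}. Apply this to the quadratic form $(\prod_x\partial_x^n)P$. Up to a common positive factor, its Hessian has entries $1+\delta_{xy}/(n+1)$ times the coefficient of $S_xS_y$ in $E_NUV$. Letting $n\to\infty$ and then $N\to\infty$ proves the first claim.

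Now take $UV=S_qS_v$ and the $4\times4$ matrix on the indices $p,u,q,v$. Setting its diagonal to zero can only lower its eigenvalues. The resulting matrix has trace zero and at most one positive eigenvalue, so its determinant is nonpositive. This determinant is $t_1^2+t_2^2+t_3^2-2(t_1t_2+t_1t_3+t_2t_3)$, where
\[
t_1=Z(\delta_p-\delta_q+\delta_u-\delta_v),\quad t_2=G(p,q)G(u,v),\quad t_3=G(p,v)G(u,q).
\]
Thus $\sqrt{t_1}\le\sqrt{t_2}+\sqrt{t_3}$, and $t_1-t_2\le3G(p,v)^{1/2}$. Averaging with the bound obtained by exchanging $u$ and $v$ gives (\ref{cov}).
\end{proof}

\begin{lemma}
\label{L4}
If $X,Y$ are averages with $\|X\|,\|Y\|\ge g>0$, then $d(X,Y)\le C(g)\,\|\im X\bar Y\|^{1/40}$.
\end{lemma}

\begin{proof}
We first show that $|Y|$ is rarely small. By rotation invariance, (D) and Hadamard's factorization,
\[
F(t)\equiv\av{e^{it\re Y}}=\av{\mathcal J_0(t|Y|)}=\prod_j(1-t^2/t_j^2),\qquad t_j>0,
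\]
where $\mathcal J_0$ is the Bessel function. The function $h(t)=\ln F(it)$ is convex, with $h(0)=0$ and $h(1)\ge b\equiv\ln(1+g^2/4)$. For $t\ge1$ with $F(t)>0$,
\[
-(\ln F)''(t)\ge\sum_j\frac{2}{t^2+t_j^2}=\frac{h'(t)}t\ge\frac bt .
\]
Let $T\ge1$. If $F>0$ on $[T,2T]$, this bound and $F(3T/2)\le1$ force $F\le e^{-bT/16}$ at an endpoint. In all cases, then, $F(t)\le e^{-bT/16}$ for some $t\in[T,2T]$.

Put $s=1/2T$. Since $\mathcal J_0(u)\ge3/4$ on $[0,1]$ and $|\mathcal J_0(u)|\le u^{-1/2}$, we get
\[
\mathrm{Prob}(|Y|\le s)\le2e^{-b/32s}+2\big\langle(s/|Y|)^{1/2}\,1_{|Y|>s}\big\rangle,\qquad 0<s\le\tfrac12 .
\]
Integrate against $s^{-11/10}ds/10$ over $[\delta,1/2]$. For $W=\av{\max(|Y|,\delta)^{-1/10}}$ this yields $W-2^{1/10}\le C(g)+W/2$. Letting $\delta\to0$ gives $\mathrm{Prob}(|Y|\le s)\le C(g)s^{1/10}$.

Now let $\epsilon=\|\im X\bar Y\|$, and view $\Gamma$ with $U=V=Y$ as a bilinear form on averages. Then
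\[
\Gamma(X,X)=\av{|X|^2|Y|^2}-2\epsilon^2,\qquad\Gamma(X,Y)=\av{\bar XY|Y|^2},\qquad\Gamma(Y,Y)=\av{|Y|^4}.
\]
Lemma \ref{L3} gives $\Gamma(X,Y)^2\ge\Gamma(X,X)\Gamma(Y,Y)$. With $\lambda=\Gamma(X,Y)/\Gamma(Y,Y)\in[0,g^{-4}]$, this reads
\[
\av{|X-\lambda Y|^2|Y|^2}\le2\epsilon^2 .
\]
Therefore $\|X-\lambda Y\|^2\le2\epsilon^2/s^2+C(g)s^{1/10}$ for all $s>0$. Take $s=\epsilon^{1/2}$ (or $s\to0$ if $\epsilon=0$) and use (\ref{dist}).
\end{proof}

\emph{Infrared bound with open boundaries.} From now until Proposition \ref{P1} we fix a regular $K>K_c$ and write $m=m(K)$. For $N=(N_1,N_2,N_3)$ let $\Lambda_N=\mathbb Z^3\cap\prod_\mu(-N_\mu,N_\mu]$; a single index denotes a cube. A \emph{flow} between averages $X,Y$ is a finitely supported real function on bonds with $X-Y=\sum_bf_b\nabla_bS$. We write $|f|_1,|f|_2$ for its $\ell^1$ and $\ell^2$ norms, and $X_x$ for the translate of $X$ by $x$.

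\begin{lemma}
\label{L5}
Let a model with couplings at most $K$ contain $\Lambda=\Lambda_N$, with coupling $K$ throughout $\Lambda$. Suppose that the bonds leaving $\Lambda$ and the bonds used by a flow $f$ all have directions in a set $I$. Then
\begin{equation}
\frac1{|\Lambda|}\sum_x\|X_x-Y_x\|^2\le\frac{4|f|_2^2}K+\frac{36|f|_1^2}{N_I},\qquad N_I=\min_{\mu\in I}N_\mu,
\label{IR}
\end{equation}
where the sum is over the $x\in\Lambda$ for which the translated flow lies in $\Lambda$.
\end{lemma}

\begin{proof}
Let $\nu$ be the Gibbs measure on $\Lambda$, periodic in the directions of $I$ and open in the others. Counting the modified bonds shows that the actual law of the phases in $\Lambda$ has density at most $e^{9K|\Lambda|/N_I}$ with respect to $\nu$.

Gaussian domination \cite{fss} gives $\av{\exp\sum_bh_b\cdot\nabla_bS}_\nu\le e^{|h|_2^2/2K}$ for $h_b\in\mathbb R^2$ supported on bonds with directions in $I$. Only reflections in those directions are needed. Indeed, among such $h$, take a maximizer of $\int\exp(-\frac K2\sum_b|\nabla_bS-h_b/K|^2)$ with the fewest nonzero entries. Reflection in the planes bisecting a nonzero entry would produce a maximizer with fewer.

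Let $T_{xb}=f_{b-x}$, so that $(T\nabla S)_x=X_x-Y_x$. The operator norm of $T$ is at most $|f|_1$, and $\mathrm{Tr}\,TT^t\le|\Lambda||f|_2^2$. Put $h=\sqrt\lambda\,T^t\xi$ with $\lambda=K/2|f|_1^2$, and average over a standard Gaussian $\xi$:
\[
\av{e^{\lambda|T\nabla S|_2^2/2}}_\nu\le\det(1-\lambda TT^t/K)^{-1}\le e^{2\lambda|\Lambda||f|_2^2/K}.
\]
The density bound and Jensen's inequality give (\ref{IR}).
\end{proof}

Consider the uniform averages over two cubes of side at least $\ell$, both contained in a cube of side $r\ge2$. They are joined, inside that cube, by a flow with
\begin{equation}
|f|_1\le Cr,\qquad|f|_2^2\le C/\ell .
\label{flow}
\end{equation}
To build it, enlarge each small cube to the large one by successive doublings. Spreading the weight from side $s$ to side $2s$, one coordinate at a time, takes a flow of size $O(s^{-2})$ on $O(s^3)$ bonds, and the norms sum geometrically.

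If the two cubes have side $\ell$ and differ by a translation in the $(1,2)$ plane, we may use $s\times s\times\ell$ plates instead. Each doubling then takes a flow of size $O(1/s\ell)$ on $O(s^2\ell)$ bonds. The resulting \emph{planar} flow has $|f|_1\le Cr$ and $|f|_2^2\le C(\ln r)^2/\ell$.

\medskip
\emph{Growth of the coherence length.} Because of its boundary term, (\ref{IR}) gives coherence only over distances of order $\sqrt L$ in a box of size $L$. We now raise the exponent from $1/2$ to $1$.

Let $G_N(z)=G(0,z)$ in the homogeneous model on $\Lambda_N$, with $G_N(z)=0$ for $z\notin\Lambda_N$. By (A) and (\ref{minor}),
\begin{equation}
G_{N+N'}(z+z')\ge G_N(z)^2G_{N'}(z')^2,\qquad G_{2N}(y-x)\ge G(x,y)\big|_{\Lambda_N}.
\label{sum}
\end{equation}
We write $[a_1,a_2,a_3\,|\,b_1,b_2,b_3]$ for the following statement: there are $C,g>0$ such that, for all large $L$,
\[
G_N(z)\ge g\quad\text{whenever }|z_\mu|\le L^{a_\mu}\text{ and }N_\mu\ge CL^{b_\mu}\quad(\mu=1,2,3).
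\]
It is preserved by lowering the $a_\mu$, raising the $b_\mu$, permuting the axes, or multiplying all six exponents by a positive number. By (\ref{sum}), constant factors in the ranges of $z$ are immaterial, and so is rounding to integers. Below, constants may depend on $K$ and on the fixed parameters of a step, but never on $L$.

\medskip
\emph{Step 1: the starting estimate.} We claim
\begin{equation}
[\tfrac12,\tfrac12,\tfrac12\,|\,1,1,1].
\label{start}
\end{equation}
Work in $\Lambda_{AL}$, and let $B$ be a cube of fixed side $\ell_0$. By (A) and (C), $\|S_{x+B}\|\ge m-o(1)$ as the distance of $x$ from the boundary diverges. For $|z|\le\sqrt L$, (\ref{IR}) and (\ref{flow}) give some $x\in\Lambda_{AL/2}$ with
\[
\|S_{x+B}-S_{x+z+B}\|^2\le C/\ell_0+C/A,
\]
where $C$ depends only on $K$. For large $\ell_0$ and $A$ we obtain $\av{S_{x+B}\bar S_{x+z+B}}\ge m^2/2$. Hence $G_{2AL}(z+w)\ge m^2/2$ for some $|w|\le\ell_0$, and (\ref{sum}) removes the bounded offset $w$.

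\medskip
\emph{Step 2: tubes.} If $b\ge b_1$ and $b>b_2+b_3$, then
\begin{equation}
[a_1,a_2,a_3\,|\,b_1,b_2,b_3]\ \Longrightarrow\ [a_2+a_3,a_2,a_3\,|\,b,b_2,b_3].
\label{tube}
\end{equation}
Take $N_\mu=CL^{b_\mu}$ and $g$ from the hypothesis, and let $Q=\{0\}\times[0,L^{a_2}]\times[0,L^{a_3}]$. Work in $\Lambda_{(T,3N_2,3N_3)}$ with $T$ arbitrarily large. By (A), $\|S_{x+Q}\|^2\ge g$ when $(x_2,x_3)\in(-N_2,N_2]\times(-N_3,N_3]$ and $x$ is far from the ends.

The straight flow from $S_Q$ to $S_{Q+ne_1}$ has $|f|_2^2=|n|/|Q|$. Apply (\ref{IR}) with $I=\{1\}$, taking $T$ so large that its last term is negligible. For $|n|\le c|Q|$ with $c$ small, some $x$ as above has $\av{S_{x+Q}\bar S_{x+Q+ne_1}}\ge g/2$. So there are sites $p,q$ with $G(p,q)\ge g/2$ and $q-p=ne_1+w$, $w\in Q-Q$.

Now switch off continuously the bonds crossing the two cross-sections at distance $L^b$ from $p$. Their area is $\mathcal A=36N_2N_3=o(L^b)$, and $q$ lies between them because $|Q|\le\mathcal A$. Use (E) with $t$ depending only on the first coordinate, of slope $1/2K\mathcal A$ between the two sites and constant elsewhere. This gives
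\[
G(p,u)\le e^{-|p_1-u_1|/4K\mathcal A}
\]
throughout the interpolation. By (\ref{cov}), $G(p,q)$ decreases in total by at most $C\mathcal A\,e^{-cL^b/\mathcal A}\to0$. Thus $G_{(2L^b,6N_2,6N_3)}(ne_1+w)\ge g/4$. The hypothesis and (\ref{sum}) remove $w$ and give (\ref{tube}).

\medskip
\emph{Step 3: links in series and in parallel.} Let $N=(L^5,L^5,L)$ or $N=(L,L,L)$. Consider a model with couplings at most $K$ that contains $\Lambda_{AN}$, with coupling $K$ there, where $A$ is a large constant. Put $\ell=L^{1/12}$ and $\Psi_x=S_{x+[0,\ell)^3}$. Rescaling (\ref{start}) gives
\begin{equation}
[\tfrac1{12},\tfrac1{12},\tfrac1{12}\,|\,\tfrac16,\tfrac16,\tfrac16],
\label{small}
\end{equation}
so $\|\Psi_x\|$ is bounded below uniformly on $\Lambda_N$. Define
\[
D(z)=D(-z)=\frac1{|\Lambda_N|}\sum_{x:\ x,\,x+z\in\Lambda_N}d(\Psi_x,\Psi_{x+z}).
\]
This quantity has three properties.

(i) If $z_\mu z'_\mu\ge0$ for all $\mu$, then $D(z+z')\le D(z)+D(z')$. This is the triangle inequality, since the intermediate point stays in the box.

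(ii) Suppose that the model is $\Lambda_{AN}$ itself, and that $D(z)\to0$ uniformly for $|z_\mu|\le L^{a_\mu}\le N_\mu=L^{b_\mu}$. Then $[a_1,a_2,a_3\,|\,b_1,b_2,b_3]$ holds. Indeed, by (\ref{dist}), $\av{\Psi_x\bar\Psi_{x+z}}$ is bounded below for some $x$. Then (\ref{sum}) and (\ref{small}) remove the resulting offset, of size at most $\ell$.

(iii) Let $z_\mu=0$. Suppose that $G_M(z+w)\ge g$ for all $|w|\le\ell$, where $M\le AN/2$ coordinatewise and $2kM_\mu\le N_\mu$. Then
\begin{equation}
D(z)\le C\Big(k^{-1/2}+\max_{0\le s\le2kM_\mu}D(se_\mu)\Big)^{1/40}.
\label{par}
\end{equation}

To prove (iii), fix $x$ with $x,x+z\in\Lambda_N$. Let $t_j=\pm2jM_\mu e_\mu$ for $0\le j<k$, with the sign pointing towards the centre of the box. Then $x+t_j$ and $x+z+t_j$ lie in $\Lambda_N$. Put $X_j=\Psi_{x+t_j}$ and $Y_j=\Psi_{x+z+t_j}$.

For fixed $u,v\in[0,\ell)^3$, Lemma \ref{L2} applies to the pairs $(x+t_j+u,\,x+z+t_j+v)$ in the disjoint boxes $x+t_j+u+\Lambda_M$. Averaging over $u,v$ gives
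\[
\Big\|\frac1k\sum_j\im X_j\bar Y_j\Big\|\le Ck^{-1/2}.
\]
Let $\epsilon_j=d(X_0,X_j)+d(Y_0,Y_j)$. The normalized averages are uniformly bounded, so $\im X_j\bar Y_j$ is within $C\epsilon_j$ in norm of $c_j\im X_0\bar Y_0$. Here $c_j=\|X_j\|\|Y_j\|/\|X_0\|\|Y_0\|$ is bounded below. Lemma \ref{L4} now gives
\[
d(X_0,Y_0)\le C\Big(k^{-1/2}+\frac1k\sum_j\epsilon_j\Big)^{1/40}.
\]
Summing over $x$ and using concavity proves (\ref{par}).

\medskip
\emph{Step 4: passing the exponent $1/2$.} As in Ref.~\cite{bodineau}, we use a flat box to reduce the cost of the lateral boundary. Take $N=(L^5,L^5,L)$ and the model $\Lambda_{AN}$. For $z_3=0$ and $|z|\le L^a$ with $2\le a<5/2$, the planar flow, (\ref{IR}) with $I=\{1,2\}$, and (\ref{dist}) give
\[
D(z)^2\le C(\ln L)^2L^{-1/12}+CL^{2a-5}.
\]
This tends to zero, and $D(z)\le L^{-1/25}$ when $|z|\le L^2$.

Apply (\ref{par}) to $z=ne_3$, $|n|\le\sqrt L$, with $\mu=1$, $k=\sqrt L$ and the cubes $M=CL$ supplied by (\ref{start}). We get $D(ne_3)\le CL^{-1/1000}$. By (i), $D(ne_3)\to0$ for $|n|\le L^{1/2+\delta}$ with $\delta=1/2000$. Hence (i) and (ii) give $[a,a,\frac12+\delta\,|\,5,5,1]$.

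Now apply (\ref{tube}) with $b>6$. Fix $a$ so close to $5/2$, and $b$ so close to $6$, that $a_0\equiv(a+\frac12+\delta)/b>1/2$. Dividing the exponents by $b$ and combining with (\ref{small}) through (\ref{sum}), we obtain
\begin{equation}
[a_0,\tfrac1{12},\tfrac1{12}\,|\,1,1,\tfrac16],\qquad\tfrac12<a_0<1 .
\label{thin}
\end{equation}

From here on $N=(L,L,L)$, and the model is any of those allowed in Step 3. By (\ref{IR}) with $I=\{1,2,3\}$ and (\ref{flow}), $D(z)\le CL^{-1/24}$ for $|z|\le L^{1/3}$. Stack $k=L^{1/12}$ of the thin boxes (\ref{thin}) along the third axis; their total height is $O(L^{1/4})$. Then (\ref{par}), and the same argument with the axes permuted, give
\begin{equation}
D(ne_\mu)\le CL^{-1/960},\qquad|n|\le L^{a_0},\quad\mu=1,2,3 .
\label{base}
\end{equation}
This holds for every sufficiently large $A$, with only the prefactor depending on $A$.

\medskip
\emph{Step 5: iteration.} Define the absolute constant $\eta>0$ by
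\[
3\eta=\tfrac1{40}\min\big\{\tfrac14(a_0-\tfrac12),\tfrac1{960}\big\}.
\]
Suppose that $[a,a,a\,|\,1,1,1]$ holds with $1/2\le a<1$. Rescale it by $s=(a-\eta)/2a<1/2$, apply (\ref{tube}) with $b=1$, and combine with (\ref{small}). The result is
\[
[a-\eta,\tfrac1{12},\tfrac1{12}\,|\,1,\tfrac12,\tfrac12].
\]
Stack $k=L^{(a_0-1/2)/2}$ of these tubes. Their total height is $o(L^{a_0})$, so (\ref{par}) and (\ref{base}) give $D(ne_\mu)\le CL^{-3\eta}$ for $|n|\le L^{a-\eta}$. Joining $O(L^{2\eta})$ such displacements by (i),
\begin{equation}
D(z)\le CL^{-\eta}\qquad\text{for }|z|\le2L^{a+\eta}.
\label{gain}
\end{equation}
If $a+\eta<1$, property (ii) allows us to repeat the argument with $a+\eta$ in place of $a$. The gain $\eta$ is the same in every round. Starting from (\ref{start}), after finitely many rounds (\ref{gain}) therefore holds for all $|z|\le2L$.

\begin{proposition}
\label{P1}
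For regular $K>K_c$ there are $A,C$ with the following property. Let a model with couplings at most $K$ contain $\Lambda_{AL}$, with coupling $K$ there. For cubes $Q,Q'\subset\Lambda_L$ of side at least $L/4$,
\[
d(S_Q,S_{Q'})\le CL^{-\eta},\qquad\|S_Q\|\ge m(K)-o(1)\qquad(L\to\infty),
\]
uniformly in the model and in the cubes.
\end{proposition}

\begin{proof}
Summing (\ref{gain}) over $z$, we find $x_0\in\Lambda_L$ such that the mean of $d(\Psi_{x_0},\Psi_x)$ over $x\in\Lambda_L$ is at most $CL^{-\eta}$. The mean of $\Psi_x$ over $Q$ differs from $S_Q$ by $O(\ell/L)$. Hence
\[
\|S_Q-\lambda_Q\tilde\Psi_{x_0}\|\le CL^{-\eta},
\]
where $\lambda_Q$ is the mean of $\|\Psi_x\|$ over $Q$ and is bounded below. The same holds for $Q'$, which gives the first bound.

For the second, compare $\Psi_x$ with $S_{x+B}$, where $B=[0,\ell_0)^3$ is fixed. By (\ref{IR}), (\ref{flow}), (A) and (C), $\lambda_Q\ge m(K)-C\ell_0^{-1/2}-o(1)$, and $\ell_0$ is arbitrary.
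\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By (A) we may assume that all couplings equal a regular $K>K_c$. Fix a large $L_0$; the finitely many cubes of side $O(L_0)$ need no discussion.

Given a site $x$, move towards the centre until the depth, that is the distance from the boundary, is at least $4AL_0$. Place there a cube $Q_x$ of side $L_0$. Enlarge it, by factors of at most two, until its side equals the depth divided by $4A$. Then continue towards the centre in steps of at most one side length, keeping this ratio. With full steps the depth grows geometrically, so each dyadic range of sides contains boundedly many cubes.

Proposition \ref{P1} applies to consecutive cubes, with $L$ twice the smaller side, and all chains end at the same central cube. Summing the errors gives $d(S_{Q_x},S_{Q_y})\le CL_0^{-\eta}\le1$, and both norms are at least $m/2$. By (\ref{dist}), $G(u,v)\ge m^2/8$ for some $u\in Q_x$, $v\in Q_y$. These sites lie within a bounded distance of $x$ and $y$, so (A) bounds $G(x,u)$ and $G(v,y)$ from below. Two applications of (\ref{minor}) complete the proof.
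\end{proof}

\section{Effect of the inhomogeneity \& exact results}
\label{inhomog}

Raising couplings increases $G$, but this alone does not control $d$, because the norms of the averages increase as well. We therefore begin by transferring coherence to inhomogeneous models. No smoothness of the couplings is needed here.

\begin{proposition}
\label{P2}
Let $U\subset\mathbb R^3$ be bounded, open and connected, let $\rr,\rr'\in U$, and let $K_0>K_c$. For each $R$ take any model containing the sites of $RU$, with couplings at least $K_0$ between them. Let $Q,Q'$ be cubes of side $\varepsilon R$ centred at $R\rr+o(R)$ and $R\rr'+o(R)$. For every sufficiently small fixed $\varepsilon$, $d(S_Q,S_{Q'})\to0$.
\end{proposition}

\begin{proof}
Lower $K_0$ to a regular value, and put $m_0=m(K_0)>0$, $X=S_Q$, $Y=S_{Q'}$. Primed expectations refer to the model with coupling $K_0$ in $RU$ and zero elsewhere. Apply Proposition \ref{P1} to a chain of boundedly many cubes following a path in $U$. With (\ref{dist}), this gives $\av{X\bar Y}'\ge m_0^2-o(1)$.

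Choose $\sigma=\pm1$, $u\in Q$ and $v\in Q'$ independently and uniformly, and set $p=\sigma(\delta_u-\delta_v)$. Let $(\tau,q)$ be an independent copy of $(\sigma,p)$, and let $\mathbb E$ average over these choices. Then
\[
\mathbb E\,Z'(p-q)=\av{(\re X\bar Y)^2}'\ge m_0^4-o(1).
\]
With probability tending to one the four sites are far apart, and then $Z'(p-q)\le m_s(K_0)^4$ by (\ref{cond}). Since $s$ is arbitrary, $\mathbb E|Z'(p-q)-m_0^4|\to0$.

Lemma \ref{L1} with $a=0$ now yields
\[
0\le\mathbb E\big[\sigma\tau Z(p+q)Z'(p-q)\big]\le-m_0^4\,\|\im X\bar Y\|^2+\mathbb E|Z'(p-q)-m_0^4|,
\]
where the norm refers to the inhomogeneous model. Thus $\|\im X\bar Y\|\to0$. By (A), $\|X\|$ and $\|Y\|$ are bounded below, so Lemma \ref{L4} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
The upper bound follows by replacing both spins by their conditional expectations in (\ref{cond}), and letting $R\to\infty$ and then $s\to\infty$.

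For the lower bound, choose a connected open $U$ containing $\rr,\rr'$, with closure in $\Omega_+$. Choose regular values
\[
K_c<K_0<\min_{\bar U}\kappa,\qquad K_0\le K_1<\kappa(\rr),\qquad K_0\le K_2<\kappa(\rr').
\]
Take disjoint closed balls in $U$ around $\rr$ and $\rr'$ on which $\kappa>K_1$ and $\kappa>K_2$, respectively. Define a comparison model on $RU$ with couplings $K_1,K_2$ in the dilated balls and $K_0$ elsewhere, and call its correlation function $G^*$.

Let $T$ be the centred cube of side $\varepsilon R$. For small $\varepsilon$ and large $R$, the couplings (\ref{trap}) dominate every translate of the comparison model by a vector of length at most $\varepsilon R$. Hence
\begin{equation}
G(x,y)\ge\frac1{|T|}\sum_{t\in T}G^*(x+t,y+t).
\label{shift}
\end{equation}

Work now in the comparison model, with $X=S_{x+T}$, $Y=S_{y+T}$ and $\varepsilon$ small. Proposition \ref{P2} gives $\|\tilde X-\tilde Y\|\to0$. Proposition \ref{P1}, applied inside each ball, and (A) give $\|X\|\ge m(K_1)-o(1)$ and $\|Y\|\ge m(K_2)-o(1)$.

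The variable $Y$ depends only on phases far from $x+T$. So the mean over $t$ of $\av{\hat S_{x+t}\bar Y}/\|Y\|$ equals $\av{X\bar Y}/\|Y\|\ge m(K_1)-o(1)$. Expanding the square and using (\ref{cond}),
\[
\frac1{|T|}\sum_{t\in T}\|\hat S_{x+t}-m(K_1)\tilde Y\|^2\le m_s(K_1)^2-m(K_1)^2+o(1).
\]
In the same way $\hat S_{y+t}$ is close to $m(K_2)\tilde X$.

Replace both spins in each term of (\ref{shift}) by their conditional expectations. By the Cauchy--Schwarz inequality, the right side tends to $m(K_1)m(K_2)$ as $R\to\infty$ and then $s\to\infty$. Finally let $K_1\uparrow\kappa(\rr)$ and $K_2\uparrow\kappa(\rr')$ through regular values.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
For a real continuous function $f$ put
\[
S_R(f)=R^{-3}\sum_xf(x/R)S_x,\qquad\mathcal M(f)=\int_\Omega f(\rr)\,m(\kappa(\rr))\,d\rr .
\]
The function $m$ has at most countably many discontinuities and vanishes below $K_c$. By the hypotheses, Theorem \ref{T2} therefore gives $G\to m(\kappa(\rr))m(\kappa(\rr'))$ for almost every pair in $\Omega^2$. Dominated convergence yields $\av{S_R(f)\overline{S_R(f')}}\to\mathcal M(f)\mathcal M(f')$.

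With $\zeta_R=S_R(1)/\mathcal M(1)$, it follows that $\|S_R(f)-\zeta_R\mathcal M(f)\|\to0$ and $\|\zeta_R\|\to1$. Applying (\ref{cond}) to four spins gives $\limsup\av{|\zeta_R|^4}\le1$. Thus $|\zeta_R|\to1$ in probability, and its phase is uniform by rotation invariance.

The fields $\psi_R$ are uniformly Lipschitz and supported in a fixed compact set, so $\sup|\psi_R-\zeta_R\psi|\to0$ in probability. Finally, $\psi$ is continuous and strictly positive on $\overline\Omega_+$. With probability tending to one, $\re(\bar\zeta_R\psi_R)>0$ on this set, which excludes both zeros and winding.
\end{proof}

The companion statement for elementary vortices follows from the classical results alone. Near $R\rr$, each $Z(a)$ with $\sum_xa_x=0$ lies between its value in a fixed open cube with coupling $\kappa(\rr)-\delta$ and its value in the same cube with zero boundary phases and coupling $\kappa(\rr)+\delta$. The other $Z(a)$ vanish. If $\kappa(\rr)>0$ is regular, (C) then shows that the local distribution of the phases converges to the homogeneous one. The vortex indicator of a plaquette is discontinuous only on a null set, so its mean converges too. This is the LDA tested in Ref.~\cite{iazzi}. Small loops thus persist in $\Omega_+$, and Theorem \ref{T3} shows that they produce no macroscopic vortex line there.

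The spherical, planar and neutron-star couplings of Ref.~\cite{iazzi} correspond to
\[
\kappa=\beta J_0\,e^{-(r_1^2+r_2^2+r_3^2)/2},\qquad\kappa=\beta J_0\,e^{-r_3^2/2},\qquad\kappa=\beta J_0\max(r_3,0)\,e^{-(r_3-r_0)^2/2},
\]
with $\Omega$ a box. In all three cases $\Omega_+$ is convex and the positive level sets have zero volume, so Theorems \ref{T2} and \ref{T3} apply whenever $\Omega_+$ is nonempty.

For the spherical trap with $\beta J_0>K_c$, the correlation with the centre stays positive as $R\to\infty$ inside the radius
\begin{equation}
\xi=R\sqrt{2\ln(\beta J_0/K_c)}
\end{equation}
and tends to zero outside it. The empirical condition $\beta J(\xi)\sim0.5$ thus becomes $\beta J(\xi)=K_c$.

\section{Conclusions}
\label{concl}

We have shown that the bulk critical coupling of the three-dimensional $XY$ model also governs finite and inhomogeneous lattices. Above it, open cubes are ordered up to their corners, and connected regions are coherent even when their couplings are rough. In a smooth trap the coarse-grained spin field is one random phase times the local bulk magnetization, so macroscopic vortex lines are absent up to the critical surface. The role played by surface tension for discrete symmetries is taken here by the estimate (\ref{par}) for links in parallel.

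Some questions are left open by these arguments. At possible discontinuities of $m$ we obtain the two bounds (\ref{main}) rather than a limit, and we give no rate for the trap correlation function. We have also not proved that different components of $\Omega_+$ acquire independent phases, which would need a quantitative decay estimate in the separating layer. Finally, rotation introduces phase shifts into (\ref{ham}) and destroys the positivity used in Section \ref{homog}. Finding the rotation frequency at which the first macroscopic line enters $\Omega_+$ is a natural next problem.

\end{document}
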